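# Fully Dynamic Distance Queries in Sublinear Time: Stretch 5/3 is the Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract**

A fully dynamic distance oracle answers approximate distance queries in a graph whose edges are inserted and deleted. In a graph with $m$ edges, Dijkstra's algorithm answers a query in $\tilde O(m)$ time with no data structure. On sparse graphs, the known oracles that beat this bound by a polynomial factor, for both updates and queries, have stretch above 2.

We present, for every fixed $\varepsilon>0$, an oracle for weighted undirected graphs with stretch $5/3+\varepsilon$, amortized update time $O(m^{1-\delta})$ and query time $O(m^{1-\delta})$, where $\delta>0$ depends only on $\varepsilon$. The oracle is randomized, assumes an oblivious sequence of updates, and does not use fast matrix multiplication.

We also show that, under the combinatorial 4-Clique hypothesis, stretch $5/3-\varepsilon$ requires $m^{1-o(1)}$ time per operation, even in sparse unweighted graphs. Under this hypothesis, $5/3$ is the threshold at which combinatorial oracles become polynomially faster than recomputation.

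# 1 Introduction

A fully dynamic distance oracle stores a graph under edge insertions and deletions. Given two vertices at distance $d$, an oracle of *stretch* $c$ returns a number between $d$ and $cd$. The baseline is to record each update and run Dijkstra's algorithm for each query. We call an oracle *truly sublinear* if its update time and query time are both $O(m^{1-\delta})$ for a constant $\delta>0$.

How much stretch does a truly sublinear oracle need? Abraham, Chechik and Talwar [1] showed that a constant suffices, and later work obtained constant stretch with arbitrarily small polynomial time [10, 11]. These constants are large. For small stretch, Bernstein's oracle [5] has stretch $2+\varepsilon$ but update time $m^{1+o(1)}$. Algebraic oracles reach stretch $1+\varepsilon$ [7], but their update time exceeds $n$, so they do not beat the baseline on sparse graphs. This paper answers the question for combinatorial oracles, up to an arbitrarily small $\varepsilon$ and assuming a standard hypothesis.

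## 1.1 Our contributions

**Distance oracle.** For every fixed $\varepsilon>0$, we give a truly sublinear oracle with stretch $5/3+\varepsilon$ (Theorem 2). It works on undirected graphs of any density with polynomially bounded weights. After $O(m^{3/2})$ preprocessing time, it takes $O(m^{1-\delta})$ amortized time per update and $O(m^{1-\delta})$ time per query, where $\delta=2^{-O(1/\varepsilon^2)}$. We know of no earlier oracle with stretch below 2 that is truly sublinear on sparse graphs, even for one fixed pair of vertices.

**Optimality of the stretch.** Under the combinatorial 4-Clique hypothesis, no combinatorial oracle with stretch $5/3-\varepsilon$ and polynomial preprocessing time is truly sublinear (Theorem 3). This is a short adaptation of known reductions [13, 14]. The oracle is our main contribution.

**Roadmap.** We review related work in §2, fix notation in §3, and outline the oracle in §4. In §5 we build two tools for graphs that only lose edges. In §6 we construct an oracle whose answers have stretch about $5/3$, plus an error term. In §7 we show that, among constantly many such oracles, one always has a small error term. We prove the lower bound in §8 and list open problems in §9.

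# 2 Related Work

**Lower bounds.** Henzinger, Krinninger, Nanongkai and Saranurak [13] showed that, under the OMv conjecture, stretch $5/3-\varepsilon$ is impossible with update time $O(m^{1/2-\delta})$ and query time $O(m^{1-\delta})$. Jin and Xu [14] showed that, under the combinatorial 4-Clique hypothesis, dynamic reachability in directed graphs needs $n^{2-o(1)}$ time per operation. For larger constant stretch, the 3SUM-based bounds of [15] have small polynomial exponents.

**Upper bounds.** Table 1 compares our oracle with earlier ones. See [8, 10] for further references, including recent algebraic algorithms.

**Table 1:** Fully dynamic distance oracles for undirected graphs. The parameters $\varepsilon,\rho>0$ are constants.

| Reference | Stretch | Update time | Query time | Remarks |
|---|---|---|---|---|
| Dijkstra | 1 | $\tilde O(1)$ | $\tilde O(m)$ | |
| [9] | 1 | $\tilde O(n^2)$ | $O(1)$ | |
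| [7] | $1+\varepsilon$ | $O(n^{1.863})$ | $O(n^{0.666})$ | Algebraic; exponents as published |
| **§7** | $5/3+\varepsilon$ | $O(m^{1-\delta})$ | $O(m^{1-\delta})$ | $\delta=\delta(\varepsilon)>0$ |
| [5] | $2+\varepsilon$ | $m^{1+o(1)}$ | $O(\log\log\log n)$ | |
| [10] | $(256/\rho^2)^{4/\rho}$ | $\tilde O(n^{\rho})$ | $\tilde O(n^{\rho/8})$ | |

**Techniques.** We use several known ideas. Working in phases, with a decremental structure for the old edges and a small graph on the endpoints of the new ones, is standard [1, 10, 16]. Sampled landmarks, and lists of the sampled vertices closer than every landmark, are due to Thorup and Zwick [18]. We use vicinities (balls together with their neighbors) and sampling proportional to degree as in Agarwal, Godfrey and Har-Peled [4]. The static oracles of Agarwal and Godfrey [3] and Agarwal [2] obtain stretch below 2, including $5/3$, by expanding vicinities more than once.

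The new ingredients are the unbalanced three-step search of §6 and the averaging over phase lengths in §7.

# 3 Notations and Definitions

The graph $G$ is undirected, has a fixed set $V$ of $n$ vertices, and has at most $m$ edges at any time, where $m\ge n$. We round $m$ up to a power of 4. Weights lie in $[1,W]$ with $W=\mathrm{poly}(m)$.

The sequence of updates has length $\mathrm{poly}(m)$ and is fixed in advance. Queries may be chosen arbitrarily. "With high probability" means with probability at least $1-m^{-C}$, for any desired constant $C$. The notation $\tilde O$ hides polylogarithmic factors. Throughout, $\kappa>1$ is a constant close to 1, and $c$ is a sufficiently large constant.

For a subgraph $H$, let $d_H$ denote distance in $H$, and let $B_H(v,r)=\{w: d_H(v,w)\le r\}$. The **volume** of a vertex set is the sum of its degrees in $H$. For $s\ge1$, the **$s$-radius** $R^H_s(v)$ is the least $r\ge0$ for which $B_H(v,r)$ has volume at least $s$. It is $\infty$ if there is no such $r$. Inclusion of balls gives

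$$R^H_s(v)\le R^H_s(w)+d_H(v,w), \tag{1}$$

$$R^{H'}_{s'}(v)\ge R^H_s(v)\quad\text{whenever } H'\subseteq H \text{ and } s'\ge s. \tag{2}$$

To draw a **$p$-sample**, choose each end of each edge independently with probability $\min(p,1)$, and take the vertices that have a chosen end. For $p\le 1$, the sample misses a set of volume $k$ with probability $(1-p)^k$.

We use one external result.

**Theorem 1** (Bernstein, Probst Gutenberg and Saranurak [6]). *Fix $\eta>0$. Consider an undirected graph with $k$ edges, weight ratio $W$ and a fixed source, undergoing edge deletions. A deterministic algorithm explicitly maintains a $(1+\eta)$-approximation of the distance from the source to every vertex, in total time $k^{1+o(1)}\,\mathrm{polylog}\,W$.*

Let $H$ undergo deletions, and let $A$ be a vertex set that can only shrink. A **tracker** for $A$ maintains, at every vertex $v$, a label between $d_H(A,v)$ and $\kappa\, d_H(A,v)$. Each label is nondecreasing and changes $O(\log m)$ times.

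Theorem 1 gives a tracker with total time $(|V(H)|+|E(H)|)\,m^{o(1)}$, as follows. Put $\kappa_0=\kappa^{1/3}$. Join a new source to each current member of $A$ by an edge of weight $\kappa_0-1$, and apply the theorem with $1+\eta=\kappa_0$. Members of $A$ get label 0. Every other vertex gets its largest estimate so far, rounded up to a power of $\kappa_0$.

# 4 Overview of our scheme

We rebuild the oracle every $t$ updates. The endpoints of edges inserted since the last rebuild are *terminals*, and the old edges form a graph $H$ that only loses edges. A shortest path consists of new edges and of *segments* in $H$ between terminals. A query runs Dijkstra's algorithm on a small graph that approximates every segment. This graph may contain all pairs of terminals, so we take $t$ slightly below $\sqrt m$.

We can afford trackers for slightly fewer than $t$ random *landmarks*. They hit all balls of volume $\alpha$, where $\alpha$ is slightly above $\sqrt m$. If a landmark is within $\lambda/3$ of a segment of length $\lambda$, the route through it has stretch $5/3$. Otherwise, a search of volume $\alpha$ from one end covers a third of the segment. Repeating the search from every vertex found would cover the middle third. But this costs $\alpha^2>m$ per terminal.

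We therefore give the second search a smaller volume $\sigma$, and let the two ends meet at a *portal*. Portals are denser than landmarks and hit all balls of volume $\beta$, where $\sigma<\beta<\alpha$. One end reaches a portal at distance at most $R_\beta$ from the segment. The other end advances a further $R_\sigma$ along the segment and looks up the nearest portals there. If these radii were equal, the advance would make up for the portal's distance from the segment, and the stretch would be $5/3$. In general, there is an error proportional to $R_\beta-R_\sigma$.

To control this error, we run $K$ oracles with different phase lengths, such that the $\beta$ of each is the $\sigma$ of the next. A longer phase has a smaller graph $H$, shorter segments and larger volumes. All three changes increase the ratio of a radius to the length of its segment. These ratios therefore telescope at every point of the shortest path, and one of the $K$ oracles has small total error.

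# 5 Lists of nearby vertices can be maintained under deletions

In this section, $H$ undergoes a fixed sequence of deletions. Here and in §6, the symbols $d$, $B$ and $R$ refer to the current $H$. Only $\mathrm{poly}(m)$ distinct balls occur over time, and they do not depend on our random choices. All union bounds are over these balls or over pairs of vertices at each time.

A **list** of a vertex $v$ is a changing collection of **entries** $(w,a)$, each satisfying $a\ge d(v,w)$ while it exists. An entry is **accurate** if $a\le\kappa\, d(v,w)$. Changing a value counts as removing one entry and creating another. The **load** of a list is the number of entries ever created in it.

The first tool starts tracking a ball once it has become small, an approach used in decremental algorithms such as [12].

**Lemma 1 (Vicinity lists).** *Fix $s\ge1$. For any vertex $v$, starting at any requested time, we can maintain a list $\Gamma_s(v)$ such that, with high probability:*

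1. *The list contains $(v,0)$. It also has an accurate entry for $w$ whenever a shortest path from $v$ to $w$ ends with an edge $(w^-,w)$ such that $\kappa^2d(v,w^-)<R_s(v)$.*
2. *Its load is $\tilde O(s)$, and each vertex occurs in $\tilde O(1)$ of the entries ever created.*
3. *The total time is $m^{1+o(1)}$, plus $s\,m^{o(1)}$ for each requested vertex.*

**Proof:** Draw $c\log m$ independent $1/(2s)$-samples, and run a tracker for each. A vertex leaves a sample when all its chosen edge ends have been deleted. With high probability, two facts hold at all times. First, every ball of volume less than $s$ is missed by some sample, since each sample misses it with probability at least $1/2$. Second, every ball missed by some sample has volume $O(s\log m)$.

Consider the $O(\log m)$ radii $D\in\{0,1,\kappa,\kappa^2,\dots\}$, up to the first one above $nW$. For a requested vertex $v$, we *open* $D$ as soon as some sample's label at $v$ exceeds $\kappa D$. That sample misses $B(v,D)$, so this ball has volume $\tilde O(s)$. We find the ball by Dijkstra's algorithm, form the subgraph of all edges incident to it, and start a tracker for $\{v\}$ in that subgraph. The list consists of $(v,0)$ and the finite labels of these local trackers. This proves parts 2 and 3.

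For part 1, let $D$ be the smallest radius that is at least $d(v,w^-)$. Then $\kappa D\le\kappa^2d(v,w^-)<R_s(v)$. So some sample misses $B(v,\kappa D)$, and $D$ has been opened. Balls only shrink, so the subgraph formed at the opening contains the given shortest path. Its tracker supplies an accurate entry for $w$. □

The second tool isolates a source by sampling and reads its name bit by bit. Isolation by sampling is the usual way to find witnesses for matrix products [17].

**Lemma 2 (Nearest-source lists).** *Fix $Q\subseteq V$ and $M\ge1$. In total time $M\,m^{1+o(1)}$, we can maintain for every vertex $z$ a list $N_Q(z)$ of members of $Q$, with load $\tilde O(M)$. With high probability, at all times, it has an accurate entry for every $q\in Q$ reachable from $z$ such that*
$$|Q\cap B(z,\kappa^2d(z,q))|\le M.$$

**Proof:** Draw $cM\log m$ independent subsets of $Q$, each containing every member with probability $1/(2M)$. Give the vertices distinct $O(\log m)$-bit names. For each subset and each bit position, split the subset into two sides according to that bit, and run a tracker for each side.

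Fix a subset and a vertex $z$. Each bit position gives two labels at $z$. Let $a$ be the maximum, over positions, of the smaller label. Suppose that $a$ is finite and that, at every position, the larger label exceeds $\kappa a$. Then the sides with the smaller labels spell a name $q$, and the subset contributes the entry $(q,a)$. Otherwise it contributes nothing.

To see that such an entry is valid, let $q^*$ be a member of the subset nearest to $z$. Then $d(z,q^*)\le a$. At every position, the side containing $q^*$ has label at most $\kappa a$, so it is the side with the smaller label. Hence $q=q^*$.

Now let $q$ satisfy the condition of the lemma. With probability at least $1/(4M)$, a given subset contains $q$ and no other vertex of $B(z,\kappa^2d(z,q))$. So with high probability some subset does. At every position, its side containing $q$ has label at most $\kappa\, d(z,q)$, and the other side has label above $\kappa^2d(z,q)$. This subset contributes an accurate entry for $q$.

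There are $\tilde O(M)$ trackers, and an entry at $z$ changes only when a label at $z$ does. The bounds on load and time follow. □

# 6 A distance oracle for one phase length

Let $\mu$ be a power of 2 with $\mu^9\le\sqrt m$. In this section we construct an oracle $\mathcal D(\mu)$ with parameters

$$t=\frac{\sqrt m}{\mu^2},\qquad \sigma=\frac{\sqrt m}{\mu^9},\qquad \beta=\frac{\sqrt m}{\mu},\qquad \alpha=\sqrt m\,\mu^3,\qquad M=\mu^4 .$$

## 6.1 Constructing the distance oracle

The oracle is rebuilt after every $t$ updates, and the time between rebuilds is a **phase**. Let $H$ consist of the edges that were present at the start of the phase and have not been deleted since. All other edges of $G$ are **new**. When an edge is inserted, its endpoints become **terminals** for the rest of the phase. There are at most $2t$ terminals.

**Portals and landmarks.** At the start of the phase, draw a $(c\log m/\beta)$-sample, whose vertices are the **portals**. Also draw a $(c\log m/\alpha)$-sample, whose vertices are **landmarks**. Finally, mark every vertex independently with probability $\min(1,c\log m/M)$. A marked vertex becomes a landmark as soon as it is a portal or a terminal. Portals and landmarks keep their status throughout the phase.

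**Claim 1.** *With high probability, the following hold at all times.*

1. *There are $\tilde O(\sqrt m\,\mu)$ portals and $\tilde O(t/\mu)$ landmarks.*
2. *Every ball of volume at least $\beta$ contains a portal.*
3. *Every ball without a landmark has volume less than $\alpha$, and contains fewer than $M$ vertices that are portals or terminals.*

**Proof:** We have $m/\beta=\sqrt m\,\mu$ and $m/\alpha=t/\mu$. Also, $(\sqrt m\,\mu+2t)/M=O(t/\mu)$. Part 1 follows from Chernoff bounds. A fixed ball violates part 2 or part 3 with probability $m^{-\Omega(c)}$, because the marks are independent of the portals and terminals. A union bound completes the proof. □

**Blocks.** Group the terminals, in order of arrival, into blocks of size $\mu^5$. Block 1 opens at the start of the phase, and block $j+1$ opens as soon as block $j$ is full. Let $Q_j$ consist of all portals and all terminals in blocks before $j$. This set is known when block $j$ opens.

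The oracle maintains the following structures on $H$, each from its creation until the end of the phase:

- A tracker for each landmark.
- The list $\Gamma_\sigma(v)$ for every vertex $v$, and the list $\Gamma_\alpha(y)$ for every terminal $y$.
- For every opened block $j$ and every vertex $z$, a **target list** $T_j(z)$. It contains the entries of $N_{Q_j}(z)$. It also contains $(x,a)$ whenever $x$ is a terminal of block $j$ and $(z,a)\in\Gamma_\alpha(x)$.

By Lemmas 1 and 2, each target list has load $\tilde O(M+\mu^5)=\tilde O(\mu^5)$.

**Chains and links.** A **chain** $y\to v\to z\to q$ of a terminal $y$ in block $j$ is a triple of current entries

$$(v,a_1)\in\Gamma_\alpha(y),\qquad (z,a_2)\in\Gamma_\sigma(v),\qquad (q,a_3)\in T_j(z).$$

Its value is $a_1+a_2+a_3$, which is at least $d(y,q)$. The vertex $q$ is a portal or a terminal. For each pair $(y,q)$, the oracle keeps the chains from $y$ to $q$ in a heap. Each nonempty heap defines a **link** between $y$ and $q$, whose weight is the smallest value in the heap.

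**Claim 2.** *With high probability, a phase takes total time $t\cdot m^{1+o(1)}/\mu$.*

**Proof:** The landmark trackers cost $(t/\mu)\,m^{1+o(1)}$. The vicinity lists cost $(m\sigma+t\alpha)\,m^{o(1)}$, where $\sigma\le t/\mu$ and $\alpha\le m/\mu$. There are at most $2t/\mu^5+1$ blocks, and each costs $\mu^4m^{1+o(1)}$, where $\mu^4\le t/\mu$. All these costs are within the bound.

To maintain the chains, we store their prefixes of one, two and three entries. Each list records the prefixes that its entries can extend, and each entry records the prefixes that use it. When an entry is created, we generate all prefixes that it makes possible. When it is removed, we discard all prefixes that use it. Each prefix is generated and discarded at most once, at cost $\tilde O(1)$.

Multiplying the three load bounds, the number of prefixes ever generated for one terminal is

$$\tilde O(\alpha\cdot\sigma\cdot\mu^5)=\tilde O(m/\mu). \tag{3}$$

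There are at most $2t$ terminals, so the claim follows. □

## 6.2 Answering distance queries

For a query $(u,v)$, each of $u$ and $v$ that is not already a terminal becomes a *temporary* terminal of the latest opened block. A temporary terminal creates no landmark and does not count toward the size of the block.

We compute the list $\Gamma_\alpha$ of a temporary terminal $y$ directly. Run Dijkstra's algorithm from $y$ in $H$, and stop just before the total degree of the scanned vertices would reach $\alpha$. Take the finite tentative distances as the entries. Every vertex at distance less than $R_\alpha(y)$ is scanned. So this list has $O(\alpha)$ entries and satisfies part 1 of Lemma 1.

**Algorithm 1** Query$(u,v)$ in the oracle $\mathcal D(\mu)$.

```
Make u and v temporary terminals, if they are not terminals
Compute their lists Γ_α and add the corresponding target entries
Enumerate their chains and compute their links
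Let X be the graph consisting of
      all new edges,
      all links, and
      an edge from each terminal to each landmark,
            weighted by the label in that landmark's tracker
Compute d_X(u, v) with Dijkstra's algorithm
Undo the temporary changes and return d_X(u, v)
```

## 6.3 Analysis

We assume that the high-probability events above hold.

**Query time.** By (3), the temporary terminals take $\tilde O(m/\mu)$ time. The graph $X$ has $O(t)$ terminals and $\tilde O(\sqrt m\,\mu)$ vertices, and each of its edges is incident to a terminal. It therefore has $\tilde O(t\sqrt m\,\mu)=\tilde O(m/\mu)$ edges. The query time is $\tilde O(m/\mu)$.

**Stretch.** Every edge of $X$ has weight at least the distance in $G$ between its endpoints. So the answer is never too small. Assume that $0<d_G(u,v)<\infty$, and fix a shortest path $P$ from $u$ to $v$ in $G$.

A **segment** is a maximal subpath of $P$ that lies in $H$ and has at least one edge. Its endpoints are terminals, possibly temporary ones. Since $H\subseteq G$, a segment is a shortest path in $H$. For a segment $S$ of length $|S|$, define its **gap** as

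$$\gamma(S)=\max_{w\in V(S)}\Big(\min\{R_\beta(w),|S|\}-\min\{R_\sigma(w),|S|\}\Big).$$

Note that $0\le\gamma(S)\le|S|$.

**Lemma 3 (Segment lemma).** *If a segment $S$ has endpoints $x$ and $y$, then*
$$d_X(x,y)\le\kappa^5\cdot\frac{5|S|+2\gamma(S)}{3}.$$

**Proof:** Write $\lambda=|S|$, $\gamma=\gamma(S)$ and $h=\kappa^2(\lambda+\gamma)/3$. It suffices to prove that $d_X(x,y)\le\kappa(\lambda+2\kappa^2h)$. Name the endpoints so that the block of $y$ is not earlier than the block of $x$.

*Case 1: some landmark is within distance $\kappa^2h$ of a vertex of $S$.* The edges of $X$ from this landmark to $x$ and $y$ have total weight at most $\kappa(\lambda+2\kappa^2h)$.

From now on, assume that there is no such landmark. By Claim 1, every vertex $z$ of $S$ has $R_\alpha(z)>\kappa^2h$, and $B(z,\kappa^2h)$ contains fewer than $M$ members of each $Q_j$. We obtain three facts.

- **(a)** Walk along $S$ from an endpoint $e$. If the vertex preceding $w$ is within distance $h$ of $e$, then $\Gamma_\alpha(e)$ has an accurate entry for $w$. This follows from Lemma 1.
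- **(b)** If $z\in V(S)$, $q\in Q_j$ and $d(z,q)\le h$, then $T_j(z)$ has an accurate entry for $q$. This follows from Lemma 2.
- **(c)** Let $j$ be the block of $y$. If $z\in V(S)$ and $d(z,x)\le h$, then $T_j(z)$ has an accurate entry for $x$. If $x$ is in an earlier block, this follows from (b). If $x$ is in block $j$, it follows from (a), or from the entry $(x,0)$ when $z=x$.

Let $y'$ be the first vertex of $S$, starting from $y$, whose distance from $y$ exceeds $h$. If there is none, let $y'=x$. By (a), $\Gamma_\alpha(y)$ has an accurate entry for $y'$.

*Case 2: $d(y',x)\le h$.* By (c), there is a chain $y\to y'\to y'\to x$ of value at most $\kappa\lambda$.

From now on, assume that $d(y',x)>h$. Let $x'$ be the first vertex of $S$, starting from $x$, whose distance from $x$ exceeds $h$. The vertices $x,x',y',y$ occur in this order, possibly with $x'=y'$. By (a), $\Gamma_\alpha(x)$ has an accurate entry for $x'$.

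Put $g=d(x',y')$. Then $g<\lambda-2h$. In particular, $h<\lambda$ and

$$\kappa^2g+\gamma<\kappa^2(\lambda+\gamma)-2h=h. \tag{4}$$

*Case 3: $\kappa^2g<R_\sigma(y')$.* Let $z$ be the neighbor of $x'$ on $S$ in the direction of $x$. The subpath from $y'$ to $z$ ends with the edge $(x',z)$. By Lemma 1, $\Gamma_\sigma(y')$ has an accurate entry for $z$. The choice of $x'$ gives $d(z,x)\le h$. By (c), there is a chain $y\to y'\to z\to x$ of value at most $\kappa\lambda$.

*Case 4: $R_\sigma(y')\le\kappa^2g$.* Let $r=\min\{R_\sigma(x'),R_\sigma(y')\}$, so that $r\le\kappa^2g$. The rest of the proof does not use the order of the blocks. By symmetry, assume that $r=R_\sigma(x')$.

By the definition of $\gamma$ and by (4),
$$\min\{R_\beta(x'),\lambda\}\le r+\gamma<h<\lambda .$$
Hence $R_\beta(x')\le r+\gamma$. By Claim 1, there is a portal $p$ with $d(x',p)\le r+\gamma<h$. Every $Q_j$ contains $p$. By (b), there is a chain $x\to x'\to x'\to p$ of value at most $\kappa\,(d(x,x')+h)$.

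Now walk from $y'$ toward $x'$, and let $z$ be the first vertex with $\kappa^2d(y',z)\ge r$. It exists because $x'$ satisfies this inequality. Either $z=y'$, or the vertex $z^-$ preceding it satisfies $\kappa^2d(y',z^-)<r\le R_\sigma(y')$. In both cases, $\Gamma_\sigma(y')$ has an accurate entry for $z$. Using $r\le\kappa^2g$ and (4),

$$d(z,p)\le\Big(g-\frac r{\kappa^2}\Big)+(r+\gamma)\le g+(\kappa^2-1)g+\gamma<h .$$

By (b), there is a chain $y\to y'\to z\to p$ of value at most
$$\kappa\,\big(d(y,z)+d(z,x')+d(x',p)\big)\le\kappa\,\big(d(y,x')+h\big).$$
The links from $x$ and $y$ to $p$ therefore have total weight at most $\kappa(\lambda+2h)$. □

The new edges of $P$ belong to $X$. Summing Lemma 3 over the segments of $P$ gives

$$d_X(u,v)\le\kappa^5\Big(\frac53\,|P|+\frac23\sum_S\gamma(S)\Big). \tag{5}$$

# 7 Distance oracle for stretch $5/3+\varepsilon$

## 7.1 Constructing the distance oracle

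Fix $0<\varepsilon<1$. Let $K=\lceil8/\varepsilon^2\rceil$, and choose $\kappa>1$ such that $\kappa^5(5/3+\varepsilon/2)\le5/3+\varepsilon$. Let $\mu_K$ be the largest power of 2 with $\mu_K^{9^K}\le\sqrt m$. For $i<K$, let $\mu_i=\mu_{i+1}^9$. Then $\mu_i^9\le\sqrt m$ for every $i$.

We start $\mathcal D(\mu_1),\dots,\mathcal D(\mu_K)$ together and pass every update to all of them. A subscript $i$ refers to $\mathcal D(\mu_i)$.

**Claim 3.** *For $i<K$, we have $\sigma_{i+1}=\beta_i$, and $H_{i+1}\subseteq H_i$ at all times.*

**Proof:** First, $\sigma_{i+1}=\sqrt m/\mu_{i+1}^9=\sqrt m/\mu_i=\beta_i$. Second, $t_i\le t_{i+1}$ are powers of 2, so $t_i$ divides $t_{i+1}$. The current phase of oracle $i+1$ therefore began no later than that of oracle $i$. An edge present throughout the former has been present throughout the latter. □

## 7.2 Answering distance queries

We query all $K$ oracles and return the smallest answer.

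## 7.3 Analysis

Fix a query and a shortest path $P$ for it. Let $\mathcal S_i$ be the set of segments of $P$ in oracle $i$. By Claim 3, each member of $\mathcal S_{i+1}$ is contained in a member of $\mathcal S_i$.

**Lemma 4 (Averaging lemma).** *For some $i$, we have $\sum_{S\in\mathcal S_i}\gamma_i(S)\le2|P|/\sqrt K$.*

**Proof:** Identify $P$ with the real interval $[0,|P|]$, so that its vertices are points and its segments are subintervals. For $S\in\mathcal S_i$ and a real point $a\in S$, define

$$f_i^-(a)=\min_{w\in V(S)}\big(R^{H_i}_{\sigma_i}(w)+|a-w|\big),\qquad f_i^+(a)=\min_{w\in V(S)}\big(R^{H_i}_{\beta_i}(w)+|a-w|\big),$$

and let
$$\phi_i^\pm(a)=\min\{1,\ f_i^\pm(a)/|S|\}.$$
If $a$ lies in no member of $\mathcal S_i$, let $\phi_i^\pm(a)=1$.

We first show that, at every point,

$$0\le\phi_1^-\le\phi_1^+\le\phi_2^-\le\phi_2^+\le\dots\le\phi_K^+\le1. \tag{6}$$

The inequality $\phi_i^-\le\phi_i^+$ follows from $\sigma_i\le\beta_i$. The inequality $\phi_i^+(a)\le\phi_{i+1}^-(a)$ is immediate if $a$ lies in no member of $\mathcal S_{i+1}$.

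Otherwise, let $a\in S'\subseteq S$, where $S'\in\mathcal S_{i+1}$ and $S\in\mathcal S_i$. Claim 3 and (2) give $R^{H_{i+1}}_{\sigma_{i+1}}\ge R^{H_i}_{\beta_i}$ at every vertex. Since $V(S')\subseteq V(S)$, it follows that $f_{i+1}^-(a)\ge f_i^+(a)$. Together with $|S'|\le|S|$, this proves (6). Consequently,

$$\sum_{i=1}^K\int_0^{|P|}\big(\phi_i^+(a)-\phi_i^-(a)\big)\,da\le|P|. \tag{7}$$

Next, fix $S\in\mathcal S_i$, with length $\lambda$ and gap $\gamma$. Let $w$ be a vertex that attains the gap. By (1), $f_i^-$ and $f_i^+$ equal the corresponding radii at every vertex of $S$. So $\lambda\phi_i^+(w)-\lambda\phi_i^-(w)=\gamma$. Both $\lambda\phi_i^+$ and $\lambda\phi_i^-$ are 1-Lipschitz on $S$. Hence, for $a\in S$,
$$\phi_i^+(a)-\phi_i^-(a)\ge\frac{\gamma-2|a-w|}{\lambda}.$$

On at least one side of $w$, the segment extends for a distance of at least $\lambda/2\ge\gamma/2$. The difference $\phi_i^+-\phi_i^-$ is nonnegative everywhere, so

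$$\int_S\big(\phi_i^+(a)-\phi_i^-(a)\big)\,da\ \ge\ \int_0^{\gamma/2}\frac{\gamma-2s}{\lambda}\,ds=\frac{\gamma^2}{4\lambda}.$$

By (7), some $i$ therefore satisfies $\sum_{S\in\mathcal S_i}\gamma_i(S)^2/|S|\le4|P|/K$. For this $i$, the Cauchy–Schwarz inequality gives

$$\sum_{S\in\mathcal S_i}\gamma_i(S)\le\Big(\sum_{S\in\mathcal S_i}\frac{\gamma_i(S)^2}{|S|}\Big)^{1/2}\Big(\sum_{S\in\mathcal S_i}|S|\Big)^{1/2}\le\frac{2|P|}{\sqrt K}.\qquad\square$$

**Theorem 2.** *For every fixed $0<\varepsilon<1$, let $\delta=\frac14\cdot9^{-\lceil8/\varepsilon^2\rceil}$. There is a randomized fully dynamic distance oracle for undirected graphs with $n\le m$ vertices, at most $m$ edges, and weights in $[1,\mathrm{poly}(m)]$, with the following guarantee. For any fixed sequence of $k\le\mathrm{poly}(m)$ updates, with high probability:*

1. *Preprocessing and all updates take total time $O(m^{3/2}+k\,m^{1-\delta})$.*
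2. *Every query $(u,v)$ takes $O(m^{1-\delta})$ time and returns a value between $d_G(u,v)$ and $(5/3+\varepsilon)\,d_G(u,v)$.*

**Proof:** There are $\mathrm{poly}(m)$ phases, so the events of §5 and §6 hold in all of them with high probability. These events do not depend on the queries.

No oracle underestimates a distance. By (5) and Lemma 4, one of them answers with stretch at most
$$\kappa^5\Big(\frac53+\frac4{3\sqrt K}\Big)\le\kappa^5\Big(\frac53+\frac\varepsilon2\Big)\le\frac53+\varepsilon .$$

Every $\mu_i$ is at least $\mu_K\ge m^{2\delta}/2$. So the query time is $\tilde O(m^{1-2\delta})=O(m^{1-\delta})$. Oracle $i$ starts at most $1+k/t_i$ phases. By Claim 2, its total time is
$$(t_i+k)\,m^{1+o(1)}/\mu_i=O(m^{3/2}+k\,m^{1-\delta}).$$
Summing over the constantly many oracles completes the proof. □

# 8 Stretch below 5/3 requires almost linear time

The **combinatorial 4-Clique hypothesis** states that no combinatorial algorithm detects a 4-clique in an $N$-vertex graph in $O(N^{4-\eta})$ time, for any $\eta>0$ [14]. We take it to include randomized algorithms. As usual, "combinatorial" is an informal term that excludes methods such as fast matrix multiplication. The oracle of Theorem 2 and the reduction below are combinatorial in this sense.

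The reduction adapts the use of 4-cliques for dynamic reachability in [14]. The ratio $5/3$ comes from the parity of paths in a layered undirected graph, as in [13].

**Theorem 3.** *Assume the combinatorial 4-Clique hypothesis, and fix $\varepsilon,\delta>0$. No combinatorial oracle with polynomial preprocessing time has stretch $5/3-\varepsilon$ and amortized update and query time $O(m^{1-\delta})$. This holds even for one fixed pair of vertices in an unweighted graph with $m=O(n)$, under an oblivious update sequence.*

**Proof:** Suppose that such an oracle exists, with preprocessing time $O(m^p)$. We may assume $p\ge1$ and $\delta<1$. Let $F$ be an $N$-vertex graph. Put $q=\lceil N^{1/(2p)}\rceil$ and $L=\lceil3/\varepsilon\rceil$. Split the vertices of $F$ into $O(N/q)$ groups of size at most $q$.

For each ordered triple $(A,B,C)$ of groups, not necessarily distinct, build a graph with six layers $A,B,B',C',C,A'$. Each layer is a separate copy of its group. Between $A$ and $B$, between $B'$ and $C'$, and between $C$ and $A'$, join each pair that is adjacent in $F$ by its own path of $L$ edges. Call these the *long paths*. Add two vertices $u$ and $v$. The graph has $O(q^2)$ edges, and we pad it to $\Theta(q^2)$ vertices. Initialize the oracle on this graph.

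Now process each vertex $w$ of $F$ as follows.

1. Insert the edge $bb'$ for every $b\in B$ adjacent to $w$, and the edge $c'c$ for every $c\in C$ adjacent to $w$.
2. For each $a\in A$ adjacent to $w$, insert $ua$ and $a'v$, query $(u,v)$, and delete these two edges.
3. Delete the edges inserted in step 1.

If $a,b,c,w$ form a clique for some $b\in B$ and $c\in C$, then the queried distance is at most $3L+4$.

Conversely, a simple path from $u$ to $v$ uses an odd number of long paths from each of the three families. If it uses one from each, it visits $u,a,b,b',c',c,a',v$ in order, for some $b$ and $c$. Then $a,b,c,w$ form a clique. So if there is no such clique, the distance is at least $5L$. Since $(5/3-\varepsilon)(3L+4)<5L$, the oracle distinguishes the two cases.

Every 4-clique of $F$ is found for some triple of groups. The operations do not depend on the answers. A bounded-error oracle can be made reliable by taking the median of $O(\log N)$ independent copies. Each vertex $w$ needs $O(q)$ operations per triple, so the total time is

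$$\tilde O\Big((N/q)^3\,\big(q^{2p}+N\cdot q\cdot q^{2-2\delta}\big)\Big)=\tilde O\big(N^{4-\delta/p}\big).$$

This contradicts the hypothesis. □

# 9 Conclusions

Every fixed stretch above $5/3$ admits a truly sublinear fully dynamic distance oracle. Under the combinatorial 4-Clique hypothesis, no fixed stretch below $5/3$ admits a combinatorial one. Several questions remain.

- Our saving $\delta=2^{-O(1/\varepsilon^2)}$ locates the threshold, but it is far too small to matter in practice. Can $\delta$ be polynomial in $\varepsilon$? Is there a truly sublinear oracle with stretch exactly $5/3$?
- Can the same stretch be achieved against adaptive updates, or with worst-case update time? Our sampling relies on an oblivious update sequence, and our update bound is amortized.
- Theorem 3 does not restrict algebraic algorithms. Can they achieve stretch below $5/3$ in truly sublinear time on graphs with $O(n)$ edges?
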